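\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hc}{{\dot{\mathcal H}^{1/2}}}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\boldsymbol u}
\newcommand{\weak}{\rightharpoonup}

\title[A scattering criterion for conformal waves]{A Lorentz-invariant scattering criterion for the conformal wave equation in $\R^{1+d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a solution to the conformal wave equation, focusing or defocusing, in any dimension $d\ge2$, is global and scatters if it is bounded in the critical space $\dot H^{1/2}\times\dot H^{-1/2}$. No symmetry is assumed. More strongly, the critical norm of a solution that fails to scatter tends to infinity in density, when time is measured by the Strichartz norm. The main ingredient is a rigidity theorem: a solution that does not radiate outside a light cone is zero.
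\end{abstract}

\maketitle

\section{Introduction}

For $d\ge2$ and $q=\frac{2(d+1)}{d-1}$, Strichartz \cite{Str} proved that free waves on $\R^{1+d}$ satisfy
\[
\|v\|_{L^q(\R^{1+d})}\le C\|\boldsymbol v(t)\|_{\Hc},
\]
where $\boldsymbol v=(v,\partial_tv)$ and $\Hc=\dot H^{1/2}\times\dot H^{-1/2}(\R^d)$. Translations, dilations and Lorentzian boosts preserve both sides. They also preserve the conformal wave equation
\begin{equation}\label{NLW}\tag{NLW}
\partial_t^2u-\Delta u=\sigma|u|^{\frac4{d-1}}u ,
\end{equation}
which is cubic when $d=3$. We take $u$ real-valued, and $\sigma=1$ (focusing) or $\sigma=-1$ (defocusing). Data in $\Hc$ give a solution on a maximal interval $[0,T_+)$, which is global and scatters if its $L^q$ norm is finite.

For the cubic equation, Negro \cite{Neg} computed the first two terms in the expansion of the largest $L^q$ norm of a small solution. For large solutions, the basic question is whether the critical norm controls the $L^q$ norm at all, or whether blow-up and failure of scattering can occur while $\|\ub(t)\|_\Hc$ stays bounded. Such a solution need not have finite energy, and it could concentrate along arbitrarily large boosts. Our main result excludes it, and shows that the critical norm cannot even be bounded for a positive proportion of the evolution.

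\begin{thm}\label{main}
Let $d\ge2$ and $\sigma=\pm1$. For all $A,\kappa>0$ there is $L<\infty$ such that every solution to \eqref{NLW} on a compact interval $I$ satisfies
\begin{equation}\label{mainineq}
\int_{\{t\in I\,:\,\|\ub(t)\|_\Hc\le A\}}\int_{\R^d}|u|^q\,dxdt\le\kappa\int_I\int_{\R^d}|u|^q\,dxdt+L .
\end{equation}
In particular:
\begin{enumerate}
\item[(i)] If $\|\ub(t)\|_\Hc\le A$ on $[0,T_+)$, then $T_+=\infty$, the solution scatters, and $\|u\|_{L^q([0,\infty)\times\R^d)}\le C(A,d)$.
\item[(ii)] If $T_+<\infty$, or if $T_+=\infty$ and $u$ does not scatter, then for every $A$
\[
\lim_{T\to T_+}\frac{\int_{\{t\in[0,T]\,:\,\|\ub(t)\|_\Hc\le A\}}\int_{\R^d}|u|^q\,dxdt}{\int_0^T\int_{\R^d}|u|^q\,dxdt}=0 .
\]
\end{enumerate}
\end{thm}

Statements of type (i) go back to Kenig and Merle \cite{KM}, for the Schr\"odinger equation. Dodson and Lawrie \cite{DL} proved that bounded radial solutions to \eqref{NLW} scatter when $d=3$; for radial results with $d=4,5$, see Rodriguez \cite{Rod}. The closest work without symmetry is that of Dodson, Lawrie, Mendelson and Murphy \cite{DLMM}, on the defocusing equation in $\R^{1+3}$ with power $3<p<5$. They leave open the cubic power, because of the Lorentz group, and the focusing sign, because their exclusion of waves travelling at the speed of light needs a Morawetz estimate; see \cite[Remarks 1.4 and 3.14]{DLMM}. Part (ii) appears to be new even for radial solutions.

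The key to the proof is the following rigidity theorem.

\begin{thm}\label{rigid}
Let $u\in L^q(\R^{1+d})$, with $\ub\in C(\R;\Hc)$, solve
\[
\partial_t^2u-\Delta u=\sigma\one_{\{|x|>|t|\}}|u|^{\frac4{d-1}}u .
\]
Suppose that the distance in $\Hc$ from $\ub(t)$ to the pairs supported in $\{|x|\le|t|\}$ tends to zero as $t\to\pm\infty$. Then $u=0$.
\end{thm}

The strategy of classifying non-radiative solutions is due to Duyckaerts, Kenig and Merle \cite{DKM}. Alexakis and Shao \cite{AS} proved a theorem of this kind for $C^2$ solutions with pointwise decay, in a range of powers which contains the defocusing conformal case but not the focusing one.

In the third section we reformulate Theorem \ref{main} for arbitrary spacelike or null hypersurfaces, building on the use of the retarded propagator in \cite{Neg}. This formulation survives the limit of infinite boosts. In the fourth section we prove Theorem \ref{rigid}. A compactness argument shows that the conserved charge associated with dilations is finite, and the absence of radiation forces it to have opposite signs in the past and in the future. In the fifth section we construct a minimal counterexample to Theorem \ref{main}, adapting the scheme of \cite{KM}. In the final section we find a light cone outside which this counterexample does not radiate. The sign of $\sigma$ plays no role, and we use neither the strong Huygens principle nor a Morawetz estimate.

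For radial defocusing solutions, Dodson \cite{Do1,Do2} proved scattering without an a priori bound. A nonlinear profile decomposition that includes boosts was obtained by Ramos \cite{Ram2}. For the focusing cubic equation, Duyckaerts and Negro \cite{DN} constructed global non-scattering solutions whose critical norm grows only like $(\log t)^{1/2}$, so the divergence in (ii) can be very slow. They conjecture a logarithmic lower bound in general. Our constant $L$ is not effective, so we obtain no rate, and we do not know whether the convergence in density in (ii) is an ordinary limit.

\section{Preliminaries}

We write $z=(t,x)$, $\|\cdot\|_r$ for the norm of $L^r(\R^{1+d})$, and
\[
\alpha=\tfrac{d-1}2,\qquad N(u)=\sigma|u|^{q-2}u,\qquad V^\pm=\{\pm t>|x|\},\qquad\Omega=\{|x|>|t|\}.
\]
Note that $q'<2<q$ and $\|N(u)\|_{q'}=\|u\|_q^{q-1}$. Let $\W$ be the real Hilbert space of real-valued free waves $f$, with norm $\|f\|=\|\boldsymbol f(0)\|_\Hc$. The retarded propagator is
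\[
RF(t)=\int_{-\infty}^t\frac{\sin((t-s)\sqrt{-\Delta})}{\sqrt{-\Delta}}F(s)\,ds .
\]
Its adjoint $R^*$ is the advanced propagator, and $E=R-R^*$ is given by the same integral over $\R$. The Strichartz estimates \cite{Str,KT} read
\begin{equation}\label{stri}
\|f\|_q\le C\|f\|,\qquad
\|RF\|_q+\sup_t\|(RF,\partial_tRF)(t)\|_\Hc+\|EF\|\le C\|F\|_{q'} .
\end{equation}
By the theorems of Rellich and Arzel\`a--Ascoli, it follows that
\begin{equation}\label{loccomp}
\{f+RF:\ \|f\|+\|F\|_{q'}\le1\}\ \text{ is precompact in }L^2_{\rm loc}(\R^{1+d}).
\end{equation}

A \emph{solution} to \eqref{NLW} on $I$ is a function with $\ub\in C(I;\Hc)$ which is in $L^q$ on compact subintervals and satisfies the Duhamel formula. By \cite{LS}, each datum has a unique maximal solution, and if $u\in L^q([0,T_+)\times\R^d)$, then $T_+=\infty$ and $u$ scatters.

Let $G$ be the group of operators $gu=\lambda^\alpha u\circ\Lambda$, where $\Lambda z=\lambda\Lambda_0z+z_0$, with $\lambda>0$, $z_0\in\R^{1+d}$, and $\Lambda_0$ a Lorentz transformation preserving $V^+$. These operators are isometries of $L^q$ and of $\W$. Since the forward fundamental solution is Lorentz-invariant and $\alpha(q-1)=\alpha+2$, we have
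\begin{equation}\label{cov}
gRN(u)=RN(gu),\qquad gEN(u)=EN(gu);
\end{equation}
compare \cite[Section 3]{Neg}. From the linear profile decomposition of Ramos we need only the extraction of one profile.

\begin{prop}[Ramos \cite{Ram1}]\label{ramos}
If $f_n$ is bounded in $\W$ and $\liminf\|f_n\|_q>0$, then there are $g_n\in G$ such that a subsequence of $g_nf_n$ has a nonzero weak limit.
\end{prop}

If $w_n$ is bounded in $L^q$ and $w_n\to w$ almost everywhere, then
\begin{equation}\label{BL}
\|w_n\|_q^q-\|w_n-w\|_q^q\to\|w\|_q^q,\qquad N(w_n)-N(w_n-w)\to N(w)\ \text{ in }L^{q'}.
\end{equation}
The first statement is the Brezis--Lieb lemma \cite{BL}. The second follows from Vitali's theorem and the bound $|N(a+b)-N(a)|^{q'}\le s|a|^q+C_s|b|^q$, valid for every $s>0$.

Finally, we fix $\eta>0$ so that $C(3\eta)^{q-2}\le\frac12$, with $C$ as in \eqref{stri}.

\begin{lem}\label{boot}
Let $S$ be measurable and let $w\in L^q$ satisfy $w=\one_S(h+RN(w))$. If $\|h\|_{L^q(S)}\le\eta$, then $\|w\|_q\le2\|h\|_{L^q(S)}$. The same holds with $R^*$ in place of $R$.
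\end{lem}
\begin{proof}
The function $X(T)=\|w\|_{L^q(t<T)}$ is continuous, vanishes at $-\infty$, and satisfies $X\le\|h\|_{L^q(S)}+CX^{q-1}$. Hence $X\le2\|h\|_{L^q(S)}\le2\eta$ whenever $X\le3\eta$, and we conclude by continuity.
\end{proof}

\section{A Lorentz-invariant formulation}

A \emph{past set} is a set $P=\{t<\phi(x)\}$, where $\phi$ is $1$-Lipschitz or identically $\pm\infty$. Equivalently, it is an open set with $P+\overline{V^-}\subset P$. The maps $\Lambda$ therefore send past sets to past sets. By the Arzel\`a--Ascoli theorem, every sequence of past sets has a subsequence whose indicator functions converge almost everywhere to that of a past set. Finite speed of propagation takes the form
\begin{equation}\label{causal}
\one_PR(\one_{P^c}F)=0,\qquad\one_{P^c}R^*(\one_PF)=0 .
\end{equation}

\begin{defn}
Let $\eps\ge0$. An \emph{$\eps$-chain}, indexed by an interval of $\Z$, consists of a function $u$, increasing past sets $P_j$, and free waves $f_j\in\W$, such that for all $i<j$ the function $u_{ij}:=\one_{P_j\setminus P_i}u$ is in $L^q$ and
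\begin{align}
\|f_j-f_i-EN(u_{ij})\|&\le\eps,\label{ch1}\\
\|u-f_i-RN(u_{ij})\|_{L^q(P_j\setminus P_i)}&\le\eps.\label{ch2}
\end{align}
The chain is \emph{exact} if $\eps=0$. Its \emph{size} is $\sup_j\|f_j\|$, its \emph{masses} are $m_j=\|u_{j,j+1}\|_q^q$, and we write
\[
M=\sum_jm_j,\qquad M^\flat=\sum_j\min(m_j,1).
\]
\end{defn}

A solution to \eqref{NLW} and increasing times $t_j$ give an exact chain, in which $P_j=\{t<t_j\}$ and $f_j$ is the free wave with data $\ub(t_j)$ at time $t_j$. In general, $f_j$ plays the role of the data on $\partial P_j$, which may be a null hypersurface.

By \eqref{cov}, $G$ acts on chains and preserves their size and masses. From \eqref{ch1} and \eqref{ch2} we also get
\begin{equation}\label{ch3}
\|u-f_j-R^*N(u_{ij})\|_{L^q(P_j\setminus P_i)}\le C\eps .
\end{equation}
Thus the time reversal of an exact chain is an exact chain. It consists of $u(-t,x)$, the sets $\{t<-\phi_{-j}(x)\}$ and the waves $f_{-j}(-t,x)$.

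\begin{lem}\label{small}
There is $\eta_1>0$ such that, if an $\eps$-chain has $\|f_k\|_q+\eps\le\eta_1$ for some $k$, then
\[
M^{1/q}\le C(\|f_k\|_q+\eps)\le\tfrac12,\qquad\sup_j\|f_j\|\le C(\|f_k\|+\eps).
\]
In particular, there is $c_0>0$ such that every exact chain with $\inf_j\|f_j\|<c_0$ has $M\le1$.
\end{lem}
\begin{proof}
Apply Lemma \ref{boot} to $u_{kj}$ for $j>k$, using \eqref{ch2}, and to $u_{ik}$ for $i<k$, using \eqref{ch3}. This bounds $M$, and then \eqref{ch1} bounds the size.
\end{proof}

We can now state the invariant form of our result.

\begin{thm}\label{chainthm}
For all $A,\kappa>0$ there are $\eps>0$ and $L<\infty$ such that every finite $\eps$-chain of size at most $A$ satisfies $M^\flat\le\kappa M+L$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{chainthm}]
The set $Z=\{t\in I:\|\ub(t)\|_\Hc\le A\}$ is compact, and we may assume it is nonempty. Let $t_0=\min Z$, and let $t_{j+1}$ be the least $t\in Z$ with $\int_{t_j}^t\int|u|^q\ge1$, as long as there is one. The process ends at some $t_\ell$, and gives an exact chain of size at most $A$ with $M^\flat=\ell$. Each of the sets $Z\cap[t_j,t_{j+1})$ and $Z\cap[t_\ell,\infty)$ contributes at most $1$ to the left-hand side of \eqref{mainineq}. That side is therefore at most $\ell+1\le\kappa M+L+1$, which proves \eqref{mainineq}.

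Part (i) is the case $\kappa=\frac12$. In (ii) the denominator tends to infinity and $\kappa$ is arbitrary.
\end{proof}

\section{Rigidity via the Mellin transform}

Let $\W^\pm$ be the closure in $\W$ of $\{EF:F\in C_c^\infty(V^\pm)\}$. By \eqref{stri}, it contains $EF$ for every $F\in L^{q'}$ that vanishes outside $V^\pm$. We will use Theorem \ref{rigid} in the following form.

\begin{prop}\label{liouville}
Let $u\in L^q$ and $f^\pm\in\W^\pm$ satisfy
\begin{equation}\label{ext}
u=\one_\Omega\big(f^-+RN(u)\big),\qquad f^+=f^-+EN(u).
\end{equation}
Then $f^+=f^-=0$ and $u=0$.
\end{prop}

We first diagonalize the dilations $D_\tau u(z)=e^{\alpha\tau}u(e^\tau z)$. For $f\in\W$ with data $(f_{(0)},f_{(1)})$ at $t=0$, and with the unitary Fourier transform, set
\[
a_f(\xi)=\hat f_{(1)}(\xi)-i|\xi|\hat f_{(0)}(\xi),\qquad
b_f(k,\omega)=\frac1{\sqrt{2\pi}}\int_0^\infty r^{\alpha-ik}a_f(r\omega)\frac{dr}r ,
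\]
where $k\in\R$ and $\omega\in\mathbb S^{d-1}$. By Plancherel's theorem, in $x$ and then in $\log r$,
\[
\iint b_f\overline{b_h}\,dkd\omega=\int a_f\overline{a_h}\,\frac{d\xi}{|\xi|}=\langle f,h\rangle+i[f,h],
\]
where $[f,h]=\int(f_{(1)}h_{(0)}-f_{(0)}h_{(1)})\,dx$ is the symplectic form. We have $a_{D_\tau f}(\xi)=e^{-\alpha\tau}a_f(e^{-\tau}\xi)$, so that
\begin{equation}\label{diag}
b_{D_\tau f}=e^{-ik\tau}b_f,\qquad[f,D_\tau f]=\iint\sin(k\tau)|b_f|^2\,dkd\omega .
\end{equation}
The definition of $E$ gives
\begin{equation}\label{Eform}
a_{EF}(\xi)=(2\pi)^{-d/2}\int e^{i(t|\xi|-x\cdot\xi)}F\,dz,\qquad[EF,h]=\int Fh\,dz .
\end{equation}

The next lemma is a form of a theorem of Buchholz \cite{Buc} in quantum field theory, which identifies the dilations as the modular group of the light cone; see also \cite{HL,CLR}. We include a direct proof.

\begin{lem}\label{kms}
If $f\in\W^\pm$, then $|b_f(-k,\omega)|=e^{\mp\pi k}|b_f(k,\omega)|$ almost everywhere.
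\end{lem}
\begin{proof}
The relation is preserved by $L^2$ limits, so we may take $f=EF$ with $F\in C_c^\infty(V^\pm)$. Since $\pm(t-x\cdot\omega)>0$ on $V^\pm$, \eqref{Eform} gives
\[
a_f(r\omega)=\int_0^\infty e^{\pm irs}H(s,\omega)\,ds,
\]
where $H$ is real, smooth and compactly supported in $s>0$. We insert a factor $e^{-\eps r}$ in the definition of $b_f$, use
\[
\int_0^\infty r^{\alpha-ik-1}e^{-(\eps\mp is)r}dr=\Gamma(\alpha-ik)(\eps\mp is)^{-\alpha+ik},
\]
and let $\eps\to0$. The result is
\[
|b_f(k,\omega)|=\frac{e^{\pm\pi k/2}}{\sqrt{2\pi}}\,|\Gamma(\alpha-ik)|\,\Big|\int_0^\infty H(s,\omega)s^{-\alpha+ik}ds\Big| .
\]
The last two factors are even in $k$, because $\alpha$ and $H$ are real.
\end{proof}

The main point is the following gain of regularity. We write $\delta_\tau=D_\tau-1$.

\begin{lem}\label{reg}
Under the assumptions of Proposition \ref{liouville}, as $\tau\to0$,
\[
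\|\delta_\tau f^+\|+\|\delta_\tau f^-\|+\|\delta_\tau u\|_q=O(\tau).
\]
\end{lem}
\begin{proof}
Let $b^\pm=b_{f^\pm}$ and $b=b^+-b^-$, and omit $\omega$ from the notation. For $k\ge1$, Lemma \ref{kms} gives $|b^+(-k)|\le\frac12|b^+(k)|$ and $|b^-(k)|\le\frac12|b^-(-k)|$. Hence
\[
|b^+(k)|\le|b(k)|+\tfrac12|b^-(-k)|,\qquad|b^-(-k)|\le|b(-k)|+\tfrac12|b^+(k)| .
\]
Adding these, we find that $|b^\pm(k)|\le2|b(k)|+2|b(-k)|$ whenever $|k|\ge1$. We multiply by $|e^{-ik\tau}-1|$, which is even in $k$ and at most $|\tau|$ for $|k|\le1$, and obtain
\begin{equation}\label{transv}
\|\delta_\tau f^\pm\|\le4\|\delta_\tau(f^+-f^-)\|+|\tau|\|f^\pm\| .
\end{equation}

Let $F_\tau=N(D_\tau u)-N(u)$. Since $\Omega$ is invariant under dilations, \eqref{cov} and \eqref{ext} give
\begin{equation}\label{diffeq}
\delta_\tau(f^+-f^-)=EF_\tau,\qquad\delta_\tau u=\one_\Omega(\delta_\tau f^-+RF_\tau).
\end{equation}
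Together with \eqref{transv}, this yields
\begin{equation}\label{apriori}
\|\delta_\tau f^\pm\|+\|\delta_\tau u\|_q\le C\big(\|F_\tau\|_{q'}+|\tau|\big),
\end{equation}
with $C$ independent of $\tau$. It remains to show that $\|F_\tau\|_{q'}=O(\tau)$.

Suppose instead that $\|F_{\tau_n}\|_{q'}/|\tau_n|\to\infty$ for some $\tau_n\to0$, and let $w_n=\delta_{\tau_n}u/\|F_{\tau_n}\|_{q'}$. By \eqref{diffeq}, \eqref{apriori} and \eqref{loccomp}, this sequence is bounded in $L^q$ and precompact in $L^2_{\rm loc}$. For a test function $\varphi$, moving the dilation onto $\varphi$ shows that $\int\varphi\,\delta_\tau u=O(\tau)$. So $w_n\to0$ as distributions, and therefore in $L^2_{\rm loc}$. On the other hand, the mean value theorem gives
\begin{equation}\label{one}
1\le C\|\Psi_nw_n\|_{q'},\qquad\text{where }\Psi_n=(|u|+|D_{\tau_n}u|)^{q-2}.
\end{equation}
The sequence $\Psi_n$ converges in $L^{q/(q-2)}$. Its limit can be approximated in that space by bounded functions $\Psi$ of compact support, and for these $\|\Psi w_n\|_{q'}\to0$, because $q'<2$. By H\"older's inequality, $\|\Psi_nw_n\|_{q'}\to0$, which contradicts \eqref{one}.
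\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
By Lemma \ref{reg}, \eqref{diag} and Fatou's lemma, $kb^\pm\in L^2$. The charges
\[
\mathcal Q^\pm:=\iint k|b^\pm|^2\,dkd\omega=\lim_{\tau\to0}\tau^{-1}[f^\pm,D_\tau f^\pm]
\]
are therefore finite, and Lemma \ref{kms} gives
\begin{equation}\label{sign}
\pm\mathcal Q^\pm=\int_{\mathbb S^{d-1}}\int_0^\infty k(1-e^{-2\pi k})|b^\pm(\pm k,\omega)|^2\,dkd\omega\ge0 .
\end{equation}

We claim that $\mathcal Q^+=\mathcal Q^-$. Let $\tilde u=D_\tau u$ and $\tilde f^\pm=D_\tau f^\pm$, which also satisfy \eqref{ext}. Using \eqref{Eform} and $E=R-R^*$, we compute
\begin{align*}
[f^+,\tilde f^+]-[f^-,\tilde f^-]
&=\int N(u)\big(\tilde f^-+RN(\tilde u)\big)-\int N(\tilde u)\big(f^-+RN(u)\big)\\
&=\int\big(N(u)\tilde u-N(\tilde u)u\big).
\end{align*}
For real $a,b$, the trapezoidal rule applied to $\int_a^bN$ shows that
\begin{align*}
N(a)b-N(b)a&=(N(a)+N(b))(b-a)-\sigma(|b|^q-|a|^q)\\
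&=\sigma\big(\tfrac2q-1\big)(|b|^q-|a|^q)+O\big((|a|+|b|)^{q-2}|b-a|^2\big).
\end{align*}
Since $\|\tilde u\|_q=\|u\|_q$, the last integral is $O(\|\delta_\tau u\|_q^2)=O(\tau^2)$. Dividing by $\tau$ proves the claim.

By \eqref{sign}, both charges vanish, so $b^\pm=0$ for $\pm k>0$. Lemma \ref{kms} then gives $f^\pm=0$, and Lemma \ref{boot} gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
With $F=\one_\Omega N(u)$ we have $u=f^-+RF=f^++R^*F$ for some $f^\pm\in\W$, and $\|\ub(t)-\boldsymbol f^\pm(t)\|_\Hc\to0$ as $t\to\pm\infty$. By the hypothesis, followed by a dilation and a mollification, $f^+$ is a limit of free waves $h$ whose data at some time $T>0$ are in $C_c^\infty(|x|<T)$. If $\chi(t)$ is smooth, zero for $t<T$ and one for $t>T+1$, then $(\partial_t^2-\Delta)(\chi h)$ belongs to $C_c^\infty(V^+)$, and $E$ maps it to $h$. Thus $f^+\in\W^+$, and likewise $f^-\in\W^-$. Proposition \ref{liouville}, applied to $\one_\Omega u$, gives $f^-=0$ and $F=0$.
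\end{proof}

\section{Existence of a minimal chain}

For $K\ge1$, we call a sequence of finite $\eps_n$-chains a \emph{$K$-sequence} if
\[
\eps_n\to0,\qquad M_n^\flat\to\infty,\qquad\limsup M_n/M_n^\flat\le K .
\]
Let $A_K\in[0,\infty]$ be the infimum of those $A$ for which there is a $K$-sequence of chains of size at most $A$, and let $A_\infty=\inf_KA_K$. The conclusion of Theorem \ref{chainthm} holds for every $A<A_\infty$. Indeed, if it fails for some $\kappa\le1$, there are $\frac1n$-chains with $M^\flat>\kappa M+n$, and these form a $\kappa^{-1}$-sequence.

From now on we suppose, for a contradiction, that $A_\infty<\infty$. With $c_0$ as in Lemma \ref{small}, we fix $K$ such that $B:=A_K$ satisfies
\begin{equation}\label{choiceK}
B^2<A_\infty^2+c_0^2 .
\end{equation}
A diagonal argument gives a $K$-sequence whose sizes have upper limit at most $B$. If $m_j+m_{j+1}<1$ in one of its chains, deleting the index $j+1$ changes neither $M$ nor $M^\flat$. So we may assume that $m_j+m_{j+1}\ge1$ throughout.

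The masses are bounded only on average. We select a typical pattern of masses, as in Furstenberg's correspondence principle.

\begin{lem}\label{pattern}
There is $\mu\in[0,\infty)^\Z$ with the following properties.
\begin{enumerate}
\item[(a)] $\mu_j+\mu_{j+1}\ge1$ for all $j$.
\item[(b)] The sums $\Sigma_\ell=\sum_{-\ell\le j<\ell}\mu_j$ and $\Sigma_\ell^\flat=\sum_{-\ell\le j<\ell}\min(\mu_j,1)$ satisfy $\ell\le\Sigma^\flat_\ell\le2\ell$ and $\limsup\Sigma_\ell/\Sigma_\ell^\flat\le K$.
\item[(c)] There is $\J\subset\Z$, unbounded above and below, such that $\mu_{j+i}\to\mu_i$ for every $i$, as $|j|\to\infty$ in $\J$.
\item[(d)] After passing to a subsequence of the chains and shifting their indices, the index sets exhaust $\Z$ and $m_j^n\to\mu_j$ for every $j$.
\end{enumerate}
\end{lem}
\begin{proof}
The $n$th chain has $\ell_n\ge M_n^\flat$ masses. Extend them periodically, and let $\nu_n$ be the average of the Dirac measures at the $\ell_n$ shifts of this sequence. These are shift-invariant probability measures on $[0,\infty)^\Z$. They are tight, because $\int\mu_0\,d\nu_n=M_n/\ell_n$ is bounded. Let $\nu$ be the weak limit of a subsequence.

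The closed set $\{\mu_0+\mu_1\ge1\}$ has $\nu_n$-measure at least $1-1/\ell_n$. So (a) holds $\nu$-almost everywhere, and it implies $\Sigma_\ell^\flat\ge\ell$. The function $\psi(\mu)=\mu_0-K\min(\mu_0,1)$ is continuous and bounded below, so
\[
\int\psi\,d\nu\le\liminf\,(M_n-KM_n^\flat)/\ell_n\le0 .
\]
By Birkhoff's theorem, $(\Sigma_\ell-K\Sigma_\ell^\flat)/(2\ell)$ converges almost everywhere to a function with nonpositive integral. Thus (b) holds on a set of positive measure. Poincar\'e's recurrence theorem gives (c) almost everywhere.

Choose $\mu$ in the support of $\nu$ satisfying (a), (b) and (c). Every open neighbourhood of $\mu$ contains, for large $n$, a fixed positive proportion of the $\ell_n$ shifts. In particular it contains shifts centred arbitrarily far from both ends of the chain, which gives (d).
\end{proof}

We call a sequence of $\eps_n$-chains $(u^n,P_j^n,f_j^n)$ \emph{minimizing} if $\eps_n\to0$, the index sets exhaust $\Z$, the sizes have upper limit at most $B$, and $m_j^n\to\mu_j$ for every $j$.

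\begin{prop}\label{PS}
Suppose that a minimizing sequence satisfies $f_0^n\weak F_0\ne0$. Then there is an exact chain $(U,Q_j,F_j)$, indexed by $\Z$, such that along a subsequence $f_j^n\to F_j$ in $\W$ and $u_{ij}^n\to U_{ij}$ in $L^q$, for all $i<j$.
\end{prop}
\begin{proof}
\emph{Step 1: the weak limit.} Along a subsequence, $f_j^n\weak F_j$ and $\one_{P_j^n}\to\one_{Q_j}$ almost everywhere, for increasing past sets $Q_j$. By \eqref{ch2},
\[
u_{ij}^n=\one_{P_j^n\setminus P_i^n}\big(f_i^n+RN(u_{ij}^n)\big)+o(1)\quad\text{in }L^q .
\]
So by \eqref{loccomp} we may also assume that each $u^n_{ij}$ converges almost everywhere. The limits have the form $U_{ij}=\one_{Q_j\setminus Q_i}U$ for a single function $U$. Since $N(u_{ij}^n)\weak N(U_{ij})$ in $L^{q'}$, we can pass to the limit in \eqref{ch1} and \eqref{ch2}, and $(U,Q_j,F_j)$ is an exact chain. Denote its masses by $\mu_j'$. As $F_0\ne0$, Lemma \ref{small} shows that $c:=\inf_j\|F_j\|>0$.

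\emph{Step 2: the remainder.} Fix $\ell$ and let $v^n=u^n-U_{-\ell,\ell}$. We claim that $(v^n,P_j^n,f_j^n-F_j)_{|j|\le\ell}$ is an $o(1)$-chain as $n\to\infty$. By dominated convergence, $v_{ij}^n=u_{ij}^n-U_{ij}+o(1)$ in $L^q$, so \eqref{BL} gives
\[
N(v_{ij}^n)=N(u_{ij}^n)-N(U_{ij})+o(1)\quad\text{in }L^{q'}.
\]
Now \eqref{ch1} follows by subtraction. So does \eqref{ch2}, because $U_{-\ell,\ell}-F_i-RN(U_{ij})$ is a fixed $L^q$ function that vanishes on $Q_j\setminus Q_i$, and hence its norm on $P_j^n\setminus P_i^n$ tends to zero.

By \eqref{BL}, the masses of the remainder converge to $\mu_j'':=\mu_j-\mu_j'\ge0$. By weak convergence,
\begin{equation}\label{pyth}
\limsup_{n\to\infty}\|f_j^n-F_j\|^2\le B^2-\|F_j\|^2\le B^2-c^2 .
\end{equation}

\emph{Step 3: the weak limit has size $B$.} If $c<c_0$, then $\sum_j\mu_j'\le1$. In this case, choosing for each $\ell$ a remainder with $n$ sufficiently large, we obtain a $K$-sequence, by Lemma \ref{pattern}(b). In view of \eqref{pyth}, this contradicts the definition of $B$.

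So $c\ge c_0$, and $B^2-c^2<A_\infty^2$ by \eqref{choiceK}. The conclusion of Theorem \ref{chainthm} therefore applies to the remainders. Letting $n\to\infty$, we find for each $\kappa>0$ an $L$, independent of $\ell$, such that
\[
\sum_{-\ell\le j<\ell}\min(\mu_j'',1)\le\kappa\Sigma_\ell+L .
\]
Since $\Sigma_\ell=O(\ell)$, the left-hand side is $o(\ell)$. By the subadditivity of $\min(\cdot,1)$,
\[
\sum_{-\ell\le j<\ell}\min(\mu_j',1)\ge\Sigma_\ell^\flat-o(\ell),\qquad\text{while}\qquad\sum_{-\ell\le j<\ell}\mu_j'\le\Sigma_\ell .
\]
Thus the restrictions of $(U,Q_j,F_j)$ to $[-\ell,\ell]$ form a $K$-sequence, and so $\sup_j\|F_j\|=B$.

\emph{Step 4: strong convergence.} Given a small $s>0$, choose $k$ with $B^2-\|F_k\|^2<s^2$. For any $\ell>|k|$ and large $n$, \eqref{pyth} and Lemma \ref{small} show that the remainder has size at most $Cs$ and $M^{1/q}\le Cs$. Since $s$ is arbitrary, the proof is complete.
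\end{proof}

\begin{cor}\label{minimal}
There is an exact chain $(u,P_j,f_j)$, indexed by $\Z$, with masses $\mu_j$ and size at most $B$, such that:
\begin{enumerate}
\item[(P1)] $f_j\weak0$ as $|j|\to\infty$ in $\J$;
\item[(P2)] every sequence in $\J$ with $|j|\to\infty$ has a subsequence along which $g_jf_j$ converges in $\W$, for suitable $g_j\in G$.
\end{enumerate}
\end{cor}
\begin{proof}
Every minimizing sequence has $\liminf\|f_0^n\|_q>0$, by Lemma \ref{small} and because $\mu_0+\mu_1\ge1$. By Propositions \ref{ramos} and \ref{PS}, it therefore has a subsequence that converges modulo $G$. Applying this to the sequence of Lemma \ref{pattern}(d) produces the chain.

By Lemma \ref{pattern}(c), the shifts of this chain by $j\in\J$, $|j|\to\infty$, are again minimizing, which gives (P2). If $f_j$ had a nonzero weak limit along such a sequence, then by Proposition \ref{PS} a subsequence of $u_{j,j+2}$ would converge in $L^q$ to a function of norm at least $1$. But $u_{j,j+2}\to0$ pointwise. This proves (P1).
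\end{proof}

\section{Exclusion of the minimal chain}

Let $(u,P_j,f_j)$ be the chain of Corollary \ref{minimal}, with $u=0$ outside $\bigcup_j(P_{j+1}\setminus P_j)$. We will use only (P1), (P2) and the fact that $u\ne0$. These properties are preserved by translations and by time reversal.

We call a past set $P$ \emph{regular} if $u\in L^q(P\setminus P_0)$, and we write
\[
e_j(P)=\|f_j\|_{L^q(P\setminus P_j)} .
\]

\begin{lem}\label{regular}
Let $P$ be a past set.
\begin{enumerate}
\item[(i)] If $e_j(P)\le\eta$ for some $j$, then $\|u\|_{L^q(P\setminus P_j)}\le2e_j(P)$, and $P$ is regular.
\item[(ii)] If $P$ is regular, then for every $j$
\begin{equation}\label{duh}
u=f_j+R(\one_{P\setminus P_j}N(u))\quad\text{on }P\setminus P_j .
\end{equation}
In particular, $e_j(P)\to0$ as $j\to+\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
For $k>j$ we have
\begin{equation}\label{finite}
f_j+RN(\one_Pu_{jk})=u_{jk}+\one_{P_k^c}f_k\quad\text{on }P\setminus P_j .
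\end{equation}
Indeed, by \eqref{causal} the factor $\one_P$ can be omitted. The identity is then \eqref{ch2} inside $P_k$, and it is \eqref{ch1} outside $P_k$, where $R^*N(u_{jk})=0$.

For (i), apply Lemma \ref{boot} with $S=(P\cap P_k)\setminus P_j$ and let $k\to\infty$. For (ii), let $k\to+\infty$ in $\J$. Then $\one_Pu_{jk}\to\one_{P\setminus P_j}u$ in $L^q$. Also $\one_{P_k^c}f_k\weak0$ in $L^q$, by (P1) and because $\one_{P_k^c}$ converges pointwise. So \eqref{finite} yields \eqref{duh}. The last assertion follows, since $\|u\|_{L^q(P\setminus P_j)}\to0$.
\end{proof}

The next lemma says that a null half-space is regular unless it contains the whole solution.

\begin{lem}\label{half}
Let $h(t,x)=t-\omega\cdot x$, with $|\omega|=1$. If $\{h<0\}$ is not regular, then $u=0$ almost everywhere on $\{h>0\}$.
\end{lem}
\begin{proof}
Let $b$ be the supremum of those $c$ for which $\{h<c\}$ is regular. Then $b\le0$. Also $b>-\infty$, because $e_0(\{h<c\})\to0$ as $c\to-\infty$. For $s>0$, Lemma \ref{regular} shows that $e_j(\{h<b+s\})>\eta$ for all $j$, while $e_j(\{h<b-s\})\to0$. Hence
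\begin{equation}\label{conc}
\liminf_{j\to+\infty}\|f_j\|_{L^q(|h-b|\le s)}\ge\eta\qquad\text{for every }s>0 .
\end{equation}

We show that all of $f_j$ must then concentrate on $\{h=b\}$. By (P2), along a sequence $j\to+\infty$ we have $g_jf_j=\lambda_j^\alpha f_j\circ\Lambda_j\to f$ in $L^q$. Write $h\circ\Lambda_j-b=\rho_jl_j$, where $\rho_j>0$ and $l_j$ is an affine function whose coefficients form a unit vector of $\R^{d+2}$. We may assume that $l_j\to l$. The set $\{l=0\}$ is a hyperplane or is empty.

If $\rho_j\ge\rho>0$ along a subsequence, then \eqref{conc} gives $\|f\|_{L^q(|l|\le s/\rho)}\ge\eta$ for every $s>0$, which is impossible. So $\rho_j\to0$, and for every $s>0$
\[
\|f_j\|_{L^q(h\ge b+s)}=\|g_jf_j\|_{L^q(\rho_jl_j\ge s)}\to0 .
\]
The time reversal of Lemma \ref{regular}(i) now shows that $\|u\|_{L^q(P_j\cap\{h\ge b+s\})}\to0$ along the same sequence. As the sets $P_j$ increase, $u=0$ on $\{h\ge b+s\}$. Letting $s\to0$ completes the proof.
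\end{proof}

After a translation, we assume that the origin is a Lebesgue density point of $\{u\ne0\}$. Let $Q^\pm=\{t<\pm|x|\}$.

\begin{lem}\label{cone}
The past set $Q^+$ is regular.
\end{lem}
\begin{proof}
The set $Q^+$ is the union of the half-spaces $H_\omega=\{t<\omega\cdot x\}$, $|\omega|=1$. Each of them is regular, by Lemma \ref{half} and our choice of origin. We first check that
\begin{equation}\label{unif}
\sup_\omega e_j(H_\omega)\to0\qquad\text{as }j\to+\infty .
\end{equation}
Given $s\in(0,\eta)$ and $\omega_0$, choose $k$ with $e_k(H_{\omega_0})<s$. By dominated convergence, $e_k(H_\omega)<s$ for $\omega$ near $\omega_0$. For these $\omega$ and all $j\ge k$, Lemma \ref{regular}(i) gives $\|u\|_{L^q(H_\omega\setminus P_j)}\le2s$, and then \eqref{duh} gives $e_j(H_\omega)\le4s$. Covering the sphere by finitely many such neighbourhoods proves \eqref{unif}.

Now let $\varphi_j=\one_{Q^+\setminus P_j}f_j$. By (P2) and the compactness of past sets, along a sequence $j\to+\infty$ we have $g_j\varphi_j\to\varphi$ in $L^q$ and almost everywhere. Suppose that $\varphi\ne0$. Choose a density point $z$ of $\{\varphi\ne0\}$ at which $g_j\varphi_j(z)\to\varphi(z)\ne0$. For large $j$ we have $\Lambda_jz\in Q^+$, so $z$ lies in a half-space $\Lambda_j^{-1}H_{\omega_j}$. This half-space contains $\{z':n_j\cdot(z'-z)>0\}$ for some unit vector $n_j$, and the $L^q$ norm of $g_j\varphi_j$ on it tends to zero, by \eqref{unif}. If $n$ is a limit point of $n_j$, it follows that $\varphi=0$ almost everywhere on $\{z':n\cdot(z'-z)>0\}$. This is impossible, as $z$ is a density point.

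Therefore $e_j(Q^+)=\|\varphi_j\|_q\to0$ along the sequence, and Lemma \ref{regular}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chainthm}]
By Lemma \ref{cone} and its time reversal, $u$ is in $L^q$ on
\[
Y=(Q^+\setminus P_0)\cup(P_0\setminus Q^-).
\]
This set contains $\Omega$, as well as the symmetric differences of $P_0$ with $Q^+$ and with $Q^-$. Let $F=\one_YN(u)$. Combining \eqref{duh}, its time reversal and \eqref{causal}, we have
\[
u=f_0+R(\one_{P_0^c}F)+R^*(\one_{P_0}F)\quad\text{on }Y .
\]
Define $f^\pm=f_0+E\big((\one_{Q^\pm}-\one_{P_0})F\big)$. Since $E=R-R^*$, the previous identity can be rewritten as
\begin{equation}\label{onY}
u=f^-+R(\one_{(Q^-)^c}F)+R^*(\one_{Q^-}F)\quad\text{on }Y .
\end{equation}
Up to a null set $\Omega=Q^+\setminus Q^-$, so by \eqref{causal} the functions $\one_\Omega u$ and $f^\pm$ satisfy \eqref{ext}.

For $j>0$, \eqref{ch1} gives
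\[
f^+=f_j+E(\one_{Q^+\setminus P_j}N(u))-E(\one_{P_j\setminus Q^+}N(u)).
\]
As $j\to+\infty$ in $\J$, the first term tends to zero weakly, by (P1), and the second strongly, by Lemma \ref{cone}. The third belongs to $\W^+$, which is weakly closed. So $f^+\in\W^+$, and in the same way $f^-\in\W^-$.

Proposition \ref{liouville} now gives $f^-=0$. By \eqref{onY} and \eqref{causal}, Lemma \ref{boot} applies with $h=0$ on $Y\setminus Q^-$, and, with $R^*$, on $Y\cap Q^-$. Thus $F=0$ and $f_0=f^-=0$. Lemma \ref{small} then shows that $u=0$, which contradicts $\mu_0+\mu_1\ge1$. We conclude that $A_\infty=\infty$.
\end{proof}

\begin{rem}
We have used only that $N$ is the gradient of a $C^2$ function which is positively homogeneous of degree $q$. The same proofs therefore give Theorems \ref{main}, \ref{rigid} and \ref{chainthm} for $\R^m$-valued systems of this form, with a potential of arbitrary sign. This includes complex-valued solutions to \eqref{NLW}.
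\end{rem}

\end{document}
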